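\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{metatheorem}[theorem]{``Theorem''}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
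\newcommand{\fS}{\mathfrak S}
\newcommand{\fT}{\mathfrak T}
\newcommand{\M}{\mathbf M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\G}{\Gamma}
\newcommand{\nb}{\nabla}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title[The cubic SNLW beyond white noise]
{The cubic stochastic nonlinear wave equation beyond space-time white noise:\\ a convergent tree expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic stochastic nonlinear wave equation (SNLW) on $\T^d$, $d\ge3$, with a fractional derivative (of order $\al$) of a space-time white noise as forcing, or with Gaussian data of the same roughness. We prove local well-posedness, after a mass renormalization, whenever the linear solution has regularity greater than $-\frac58$. On $\T^3$ this is the range $\al<\frac18$. It contains the white noise case and goes beyond the regularity $-\frac12$ of the hyperbolic $\Phi^4_3$-model, reached by Bringmann, Deng, Nahmod, and Yue (2024).

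The solution is the sum of an absolutely convergent series of renormalized, frequency-localized trees. (i)~We show that this infinite series is controlled by moment bounds for finitely many trees. (ii)~We prove these bounds, for trees of any size, by a multiscale lattice point count.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Singular stochastic wave equations}

The subject of this paper is the cubic stochastic nonlinear wave equation (SNLW) on $\T^d=(\R/2\pi\Z)^d$, $d\ge3$:
\begin{equation}\label{SNLW}
\begin{cases}
\dt^2u+2\nu\dt u+(1-\Delta)u+u^3=\mathsf a\jb\nb^\al\xi\\
(u,\dt u)|_{t=0}=(u_0,u_1)+\mathsf b\,(u_0^\omega,u_1^\omega).
\end{cases}
\end{equation}
Here $\xi$ is a space-time white noise, $\nu\ge0$, $\mathsf a,\mathsf b\in\R$, and
\[
(u_0^\omega,u_1^\omega)=\Big(\sum_{k\in\Z^d}\jb k^{\al-1}g_ke^{ik\cdot x},\ \sum_{k\in\Z^d}\jb k^{\al}h_ke^{ik\cdot x}\Big).
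\]
The $g_k,h_k$ are standard complex Gaussians, independent of $\xi$ and of each other apart from the conditions $g_{-k}=\overline{g_k}$, $h_{-k}=\overline{h_k}$. Thus \eqref{SNLW} includes the forced equation, with or without damping, and the random data problem. The linear solution has spatial regularity just below $-\be_0$, where
\[
\be_0=\al+\tfrac d2-1 .
\]

For singular parabolic equations there is a general local theory \cite{Hairer,BCCH}, and random tensors provide one for Schr\"odinger equations \cite{DNY}. Wave equations have had to be treated one at a time. Oh and Okamoto \cite{OO} asked how rough a noise their solution theory can bear. For the quadratic equation on $\T^2$, they found that the known methods stop at $\be_0=\frac12$, earlier than for the heat equation and earlier than scaling predicts. See \cite{LLLOT} for the regime past that threshold.

The same question is of most interest for the cubic equation on $\T^3$, where $\al=0$ (that is, $\be_0=\frac12$) corresponds to the $\Phi^4_3$-model. Burq and Tzvetkov \cite{BT} treated $\be_0<0$, and Oh, Pocovnicu, and Tzvetkov \cite{OPT} treated $\be_0<\frac14$. Oh, Wang, and Zine \cite{OWZ}, building on Bringmann's work \cite{Bring}, reached $\be_0<\frac12$. They left the white noise case as an open problem \cite[Remark 1.6]{OWZ}; for white noise with stronger dispersion, see \cite{LTW,Liu}. The deepest result so far is due to Bringmann, Deng, Nahmod, and Yue \cite{BDNY}, who solved the unforced equation with data drawn from the Gibbs measure, at $\be_0=\frac12$. Their local theory combines a paracontrolled ansatz designed for this regularity with random tensor and molecule estimates.

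We know of no well-posedness result for \eqref{SNLW} with $\be_0>\frac12$, and none with $\be_0\geq0$ when $d\ge4$. Informally, we prove the following.

\begin{metatheorem}
In every dimension $d\ge3$, the renormalized cubic SNLW \eqref{SNLW} is locally well-posed for $\be_0<\frac58$. In particular, it is locally well-posed on $\T^3$ for $\al<\frac18$.
\end{metatheorem}

\subsection{Main result}

Let $\chi\in C_c^\infty(\R^d)$ be real, even, and equal to $1$ near the origin, and let $\pi_N$ be the Fourier multiplier with symbol $\chi(k/N)$. The regularized equation is
\begin{equation}\label{SNLWN}
\begin{cases}
\dt^2u_N+2\nu\dt u_N+(1-\Delta)u_N+u_N^3-c_N(t)u_N=\mathsf a\jb\nb^\al\pi_N\xi\\
(u_N,\dt u_N)|_{t=0}=\pi_N\big((u_0,u_1)+\mathsf b\,(u_0^\omega,u_1^\omega)\big).
\end{cases}
\end{equation}
Set $\cH^s=H^s(\T^d)\times H^{s-1}(\T^d)$ and $\cL=(\dt+\nu)^2+1-\Delta$. Let $X$ solve $\cL X=\mathsf a\jb\nb^\al\xi$ with data $\mathsf b\,(u_0^\omega,u_1^\omega)$.

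\begin{theorem}\label{THM:main}
Let $d\ge3$, $\be_0<\frac58$, and $s>\frac d2-\frac58$. There exist $T_0,\theta>0$, deterministic functions $c_N\in C([0,T_0])$ \textup(see \eqref{cN}\textup), and a random variable $\cC$ with finite moments of all orders, such that the following holds almost surely. Let $(u_0,u_1)\in\cH^s$ be arbitrary and put
\[
T=\big(\cC+\|(u_0,u_1)\|_{\cH^s}\big)^{-\theta}\le T_0 .
\]
\begin{itemize}
\item[(i)] For every $N\in\N$, the spatially smooth solution $u_N$ of \eqref{SNLWN} exists on $[0,T]$.
\item[(ii)] As $N\to\infty$, $u_N-\pi_NX$ converges in $C([0,T];H^{-\frac38})$. In particular, $u_N$ converges to a limit $u$ in $C([0,T];H^{-\frac58})$.
\item[(iii)] The limit $u$ is the sum of an absolutely convergent series of renormalized trees. It does not depend on $\chi$, and it depends analytically on $(u_0,u_1)$.
\end{itemize}
\end{theorem}

On $\T^3$ the condition on $s$ is $s>\frac78$, which allows all data of finite energy.

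\subsection{A convergent tree expansion}

The usual strategy expands the solution to a finite order and solves an equation for the remainder. It becomes harder as $\be_0$ grows, since the product of $X^2$ with even a smooth function is rough, so that further expansion does not improve the remainder. We expand to infinite order instead, and there is no remainder.

Attach a dyadic frequency to every node of a Picard tree $\tau$, and let $\M(\tau)$ be the product of these frequencies. Regard the renormalized tree as a random multilinear operator, acting on arbitrary functions placed at some of its leaves. In Proposition \ref{PROP:sto} we show that this operator has size $\M(\tau)^{-\eps}$, with $\eps>0$ \emph{independent of the tree}. The constant in this bound depends on the shape of the tree in an uncontrolled way, so the bound cannot be summed directly.

To sum it, we cut a large tree at every $h$th generation and estimate the pieces pathwise. The pieces have only finitely many shapes. Each cut loses a large but fixed power of the frequency at the cut. However, there are $h$ ways to place the cuts, and for one of them the total loss is $\M(\tau)^{O(1/h)}$. For large $h$ this is smaller than the gain. No Strichartz estimate, random matrix bound, or ansatz is needed.

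Several ingredients are borrowed. The averaging over cuts is Baker's shifting argument from graph algorithms \cite{Baker}. Convergent expansions for singular elliptic equations were obtained, by a different method, by Duch \cite{Duch}. The symmetrization in Subsections \ref{SUB:sun} and \ref{SUB:diag} is the sine cancellation of \cite{GKO,Bring,BDNY}, and the counterterm $\gamma_N$ below is modeled on \cite{BDNY}. Lattice point counting on Feynman graphs is used in \cite{DH,BDNY}, and power counting scale by scale is classical in field theory \cite{Riv}. What is added here on the stochastic side is an orientation of the graph adapted to all scales at once, which yields half a derivative of multilinear smoothing per vertex.

\begin{remark}
Probabilistic scaling gives the critical value $\be_0=\frac34$, and high-high-to-low interactions give $\frac{d+1}6$, which is $\frac23$ on $\T^3$; see \cite{DNY2}. Theorem \ref{THM:main} does not reach these values, and we make no claim for $\be_0\ge\frac58$. At $\frac58$, several diagrams that we do not renormalize become marginal in Subsection \ref{SUB:power}. One example is the self-energy with four vertices, whose degree is $8\be_0-5$.
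\end{remark}

\begin{remark}
Our result is local in time, and, as in \cite{OO,OWZ}, the counterterms depend on time. It does not contain the theorem of \cite{BDNY}, which is global and concerns non-Gaussian data. The smoothness of $\chi$ is used in the proof.
\end{remark}

Section \ref{SEC:2} contains notation and two elementary lemmas. In Section \ref{SEC:3} we define the trees, state the estimates on them, and deduce Theorem \ref{THM:main}. The estimates are proved in Section \ref{SEC:4}.

\section{Basic lemmas}\label{SEC:2}

\subsection{Notations}

We fix $\be$ and $\kk$ with
\[
\max\big(\tfrac12,\be_0,\tfrac d2-s\big)<\be<\tfrac58,\qquad \kk=4\be-2\in(0,\tfrac12).
\]
Implicit constants never depend on $N$. The torus carries its normalized measure. A symbol of order $m$ is a function on $\R^d$ with $|\nb^jc(k)|\les_j\jb k^{m-j}$ for all $j$. For dyadic $M\ge1$, let $A_M=\{M/2\le|k|\le2M\}$, except that $A_1=\{|k|\le2\}$. The Littlewood--Paley projectors $P_M$ have smooth even symbols supported in $A_M$, and they sum to the identity.

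The Duhamel operator $\I=\cL^{-1}$ acts on the $k$th Fourier mode by
\[
\I F(t)=\int_0^tR(t-t',k)F(t')\,dt',\qquad R(t,k)=\ind_{t>0}\,e^{-\nu t}\frac{\sin(t\jb k)}{\jb k}.
\]
When $k$ is understood, we write $R_{t'}=R(\cdot-t',k)$.

\subsection{A counting estimate}

The next lemma is known; see \cite{Bring,BDNY,DNY2}.

\begin{lemma}\label{LEM:count}
Let $d\ge3$, $M\ge1$, $q\in\Z^d$, and let $I$ be an interval of length $1$. Then
\begin{align*}
\#\{k\in\Z^d:|k|\le M,\ \jb k-\jb{q-k}\in I\}&\les M^d/\min(M,\jb q),\\
\#\{k\in\Z^d:|k|\le M,\ \jb k+\jb{q-k}\in I\}&\les M^{d-1}.
\end{align*}
\end{lemma}

\begin{proof}
The case $q=0$ is clear. Otherwise, after enlarging $I$ and $M$ by $O(1)$, it suffices to bound the volume of the corresponding sets with $|\cdot|$ in place of $\jb\cdot$. In the variables $\rho=|k|$ and $\rho'=|q-k|$, Lebesgue measure has density $cy^{d-3}\rho\rho'/|q|$, where $y\le\rho$ is the distance from $k$ to $\R q$. This density is $O(M^{d-1}/\min(M,|q|))$. Finally, $\rho+\rho'$ ranges over an interval of length $O(M)$, and $\rho-\rho'$ over one of length $O(\min(M,|q|))$.
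\end{proof}

\subsection{Orientations of graphs}

Graphs may have multiple edges but no loops. A \emph{block} is a maximal connected subgraph that has an edge and has no cut vertex of its own. An orientation is \emph{bipolar} if it is acyclic and has exactly one source and one sink, called its \emph{poles}. The following lemma is a multiscale version of the $st$-numbering of \cite{LEC}.

\begin{lemma}\label{LEM:orient}
Let $\HH$ be a graph consisting of one block, with edges $e_1,\dots,e_n$, and let $\HH_j$ be the subgraph formed by $e_1,\dots,e_j$. Given vertices $x_-\ne x_+$, there is a bipolar orientation of $\HH$ with source $x_-$ and sink $x_+$ such that, for every $j$:
\begin{itemize}
\item[(i)] each block $B$ of $\HH_j$ is bipolar, and each pole of $B$ is $x_-$, $x_+$, or an endpoint of an edge outside $B$;
\item[(ii)] a vertex common to two blocks of $\HH_j$ is a pole of at least one of them.
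\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $n$; the case $n=1$ is trivial. The blocks of $\HH_{n-1}$ form a chain $B_1,\dots,B_m$. That is, there are distinct vertices $y_0,\dots,y_m$ with $y_{i-1},y_i\in B_i$, the blocks meet only at these vertices, and $e_n$ joins $y_0$ to $y_m$.

Let $B_p,\dots,B_q$ be a minimal subchain containing $x_-$ and $x_+$, numbered so that $x_-\in B_p$ and $x_+\in B_q$. By induction, orient its blocks with poles $(x_-,y_p),(y_p,y_{p+1}),\dots,(y_{q-1},x_+)$, or $(x_-,x_+)$ if $p=q$. Their union is bipolar. Fix a linear order of its vertices compatible with the orientation.

The other blocks, together with $e_n$, form a chain joining $y_{p-1}$ to $y_q$. Orient this chain from the earlier of these two vertices to the later, applying the induction hypothesis to each $B_i$ with poles $y_{i-1}$ and $y_i$. Then $\HH$ is bipolar with poles $x_\pm$.

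For $j<n$, every block of $\HH_j$ lies in some $B_i$, and (i) follows from the induction hypothesis. So does (ii) for two blocks in the same $B_i$. Otherwise the common vertex is some $y_i$. By construction it is a pole of $B_i$ or of $B_{i+1}$, and then it is a pole of every sub-block of that block which contains it.
\end{proof}

\subsection{Tools from stochastic analysis}

We use two standard facts; see \cite[Chapters 3 and 5]{Janson}. The first is Wick's formula. A product of Wick monomials in centered Gaussian variables is the sum, over all partial pairings of variables from different monomials, of the covariances of the pairs times the Wick product of the unpaired variables. The second is hypercontractivity. If $Z$ is a Hilbert space valued random variable in the Wiener chaos of order at most $n$, then $\|Z\|_{L^p(\Omega)}\les_{p,n}\|Z\|_{L^2(\Omega)}$ for all $p<\infty$.

\section{The cubic wave equation with rough noise}\label{SEC:3}

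\subsection{Reformulation of SNLW}

Let $X_N=\pi_NX$, and let $z_N$ solve $\cL z_N=0$ with data $\pi_N(u_0,u_1)$. We often omit $N$ from the notation. For $0\le t'\le t\le1$, the It\^o isometry gives
\begin{equation}\label{cov}
\begin{split}
C(t,t',k)&:=\E\big[\ft X_N(t,k)\ft X_N(t',-k)\big]\\
&\phantom{:}=\vartheta(t,t')\,c(k)\cos((t-t')\jb k)+\sum_j\vartheta_j(t,t')\,c_j(k)\,e^{\pm it\jb k\pm it'\jb k},
\end{split}
\end{equation}
where
\[
c(k)=\chi(k/N)^2\jb k^{2\be_0-d},\qquad
\vartheta(t,t')=e^{-\nu(t+t')}\Big(\mathsf b^2+\frac{\mathsf a^2}2\int_0^{t'}e^{2\nu r}dr\Big).
\]
The sum is finite, the $\vartheta_j$ are smooth, and each $c_j$ is $\chi(k/N)^2$ times a fixed symbol of order $2\be_0-d-1$. Since $\be>\be_0$, the symbols $c$ and $c_j$ converge at a rate $N^{-\dl}$, for some $\dl>0$, in the classes of order $2\be-d$ and $2\be-d-1$, respectively. By Doob's inequality, there is also a random variable $\cC$ with finite moments such that, for all dyadic $M$,
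\begin{equation}\label{Xbd}
\sum_{k\in A_M}\sup_{0\le t\le1}\Big(|\ft X(t,k)|^2+\jb k^{-2}|\dt\ft X(t,k)|^2\Big)\le\cC^2M^{2\be}.
\end{equation}

Define the sunset kernel and its local part by
\[
\G(t,t',k)=\sum_{k_0+k_1+k_2=k}R(t-t',k_0)\,C(t,t',k_1)\,C(t,t',k_2),\qquad
\gamma_N(t)=\int_0^t\G(t,t',0)\,dt'.
\]
Let $\cR$ act on the $k$th mode by $\cR f(t)=\int_0^t\G(t,t',k)f(t')\,dt'$, and set $\fS=\cR-\gamma_N(t)$. The next lemma is proved in Subsection \ref{SUB:sun}.

\begin{lemma}\label{LEM:sun}
Let $k\in\Z^d$ and $\ld\ge\jb k$. On the $k$th mode, for $0\le t\le1$, we can write
\begin{equation}\label{Srep}
\fS f(t)=m_0(t)f(t)+\int_0^tm_1(t,t')f(t')\,dt'+\int_0^tm_2(t,t')f'(t')\,dt',
\end{equation}
where
\[
|m_0(t)|+\int_0^t|m_1(t,t')|\,dt'\les\ld^\kk,\qquad |m_2(t,t')|\les(t-t')^{-\kk}\ind_{t-t'<1/\ld}.
\]
Moreover, as an operator from $H^1_t$ to $L^\infty_t$, $\fS$ is within $O(N^{-\dl}\jb k^\kk)$ of a limit that does not depend on $\chi$.
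\end{lemma}

By the lemma, the kernel $(\fS R_{t'})(t)$ of $\fS\I$ is $O(\jb k^{\kk-1})$. We can therefore fix $J=[0,T_0]\subset[0,1]$ such that $18\fS\I$ has norm at most $\frac12$ on $L^\infty(J)$, for all $k$ and $N$. Put
\[
\fT=(1-18\fS\I)^{-1}18\fS,\qquad\D=\I\fT .
\]
These operators are causal. They satisfy
\begin{equation}\label{res}
(1-18\I\fS)(1+\D)=1
\end{equation}
and, on the $k$th mode,
\begin{equation}\label{Tbd}
\|\fT f\|_{L^\infty(J)}\les\ld^\kk\|f\|_{L^\infty(J)}+\ld^{\kk-1}\|f'\|_{L^\infty(J)},\qquad\ld\ge\jb k .
\end{equation}
We shall remove all sunset diagrams from the expansion and restore their finite part through $\D$.

\subsection{Renormalized trees}

A \emph{tree} is a finite rooted ordered tree in which each node is either a \emph{leaf} or a \emph{vertex} with three children. Each leaf is either a \emph{noise leaf} or an \emph{input}. Each node $v$ carries a dyadic label $M_v\ge1$ and a mark $\iota_v\in\{0,1\}$. It is \emph{bare} if $\iota_v=0$ and \emph{dressed} otherwise. The \emph{shape} of a tree consists of all this information except the labels. We set
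\[
\cP_v=P_{M_v}\D^{\iota_v},\qquad\M(\tau)=\prod_{\text{nodes }v\text{ of }\tau}M_v .
\]

We now define a function $\Pi_\tau$ on $J\times\T^d$, which depends linearly on a function $f_\ell$ placed at each input $\ell$. For a noise leaf, $\Pi_\ell=\cP_\ell X_N$. For an input, $\Pi_\ell$ is the restriction of $\D^{\iota_\ell}f_\ell$ to the frequencies $A_{M_\ell}$. If the root $v$ of $\tau$ has subtrees $\tau_1,\tau_2,\tau_3$, then
\begin{equation}\label{Pi}
\Pi_\tau=-\cP_v\I\Big(\Pi_{\tau_1}\Pi_{\tau_2}\Pi_{\tau_3}-\sum_p\cO_p\Pi_{\tau(p)}\Big).
\end{equation}
The sum is over the \emph{patterns} $p$ with top $v$. These are sets of nodes of the following two kinds.
\begin{itemize}
\item A \emph{tadpole} consists of $v$ and two of its subtrees $\tau',\tau''$, provided that they have no inputs and at most six vertices together. We put $\cO_pf=\E[\Pi_{\tau'}\Pi_{\tau''}]f$.
\item A \emph{sunset} consists of $v$, a bare vertex $w$ that is a child of $v$, and four bare noise leaves: two children $\ell_1,\ell_2$ of $v$ and two children $\ell_3,\ell_4$ of $w$. With $f$ held fixed in the expectation, we put
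\[
\cO_pf=-\E\big[\wick{\Pi_{\ell_1}\Pi_{\ell_2}}\,P_{M_w}\I\big(\wick{\Pi_{\ell_3}\Pi_{\ell_4}}\,f\big)\big].
\]
\end{itemize}
In both cases exactly one subtree hangs from $p$, and it is denoted by $\tau(p)$. The operators $\cO_p$ are deterministic and causal. The counterterm in \eqref{SNLWN} is
\begin{equation}\label{cN}
c_N=3\sigma_N-18\gamma_N-\nu^2,\qquad\sigma_N(t)=\sum_{\tau',\tau''}\E\big[\Pi_{\tau'}(t,x)\Pi_{\tau''}(t,x)\big],
\end{equation}
where $(\tau',\tau'')$ runs over all ordered pairs of trees that have no inputs and at most six vertices together. For fixed $N$ this sum is finite, and it is independent of $x$.

Inputs are measured in the norm
\[
\|f\|_\cE^2=\inf\Big\{\sum_{\pm}\sum_{\mu\in\Z}\jb\mu^2\|f_{\pm,\mu}\|_{H^{\frac d2-\be}}^2:\ f(t)=\sum_{\pm}\sum_{\mu\in\Z}e^{it(\mu\pm\jb\nb)}f_{\pm,\mu}\text{ on }J\Big\},
\]
and outputs in the norm
\[
\|g\|_\cY=\|g\|_{C(J;H^{-3/8})}+\|\dt g\|_{L^4(J;H^{-11/8})}.
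\]
Note that $\|z_N\|_\cE\les\|(u_0,u_1)\|_{\cH^s}$. If $\tau$ has $m\ge0$ inputs, let $\|\Pi_\tau\|$ be the norm of $\Pi_\tau$ as an $m$-linear map from $\cE^m$ to $\cY$. The following is our main stochastic estimate.

\begin{proposition}\label{PROP:sto}
There is $\eps=\eps(d,\be)\in(0,1)$ such that, for every tree $\tau$ with at least one vertex and every $p<\infty$,
\[
\Big\|\sup_{N}\|\Pi_\tau\|\Big\|_{L^p(\Omega)}\les\M(\tau)^{-\eps}.
\]
The implicit constant depends on $p$ and on the shape of $\tau$, but not on the labels.
\end{proposition}

\subsection{Summation of the trees}

Let $U_\tau$ denote $\Pi_\tau$ with $f_\ell=P_{M_\ell}z_N$ at each input $\ell$.

\begin{proposition}\label{PROP:sum}
There exist $h\in\N$, $C>0$, and a random variable $\cC\ge1$ with finite moments such that the following holds almost surely. For all $(u_0,u_1)\in\cH^s$, all $0<T\le T_0$, and every tree $\tau$ with $n\ge1$ vertices,
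\[
\sup_N\|U_\tau\|_{C([0,T];H^{-3/8})}\le(C\rho)^{7n}\,T^{\frac14(3^{-h}n-1)}\,\M(\tau)^{-\frac\eps4},\qquad\rho=\cC+\|(u_0,u_1)\|_{\cH^s}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: bounds for the pieces.}
There is an exponent $A=A(d)$ for which the following three crude estimates hold. First, for a leaf $\ell$, \eqref{Xbd} and \eqref{Tbd} give
\begin{equation}\label{cr1}
\|U_\ell\|_\cE\les\rho M_\ell^A .
\end{equation}
Second, patterns have finitely many shapes. Hence Bernstein's inequality gives, for a pattern $p$ with top $v$,
\begin{equation}\label{cr2}
\|\cP_v\I\cO_pf\|_\cY\les\M(p)^A\|f\|_\cE .
\end{equation}
Third, let $g$ have frequencies in $A_M$ and satisfy $g(0)=0$. Expanding an $H^1_t$-extension of $e^{-it\jb\nb}g(t\wedge T)$ in a Fourier series, and using H\"older's inequality on $[0,T]$, we get
\begin{equation}\label{cr3}
\|g(\cdot\wedge T)\|_\cE\les T^{\frac14}M^A\|g\|_\cY .
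\end{equation}

Fix $h$ with $15(2A+1)/h\le\eps/4$. Only finitely many shapes have height at most $h$. Summing Proposition \ref{PROP:sto} over their labels and enlarging $\cC$, we obtain
\begin{equation}\label{piece}
\sup_N\|\Pi_S\|\le\cC\,\M(S)^{-\frac\eps2}
\end{equation}
for every tree $S$ of height at most $h$ that has a vertex. The rest of the proof is deterministic.

\smallskip
\emph{Step 2: choice of the cuts.}
Given $r\in\{0,\dots,h-1\}$, call a node of $\tau$ \emph{near} if its depth is within distance $7$ of $r+h\Z$. Each node is near for at most $15$ values of $r$. Hence we can choose $r$ such that
\begin{equation}\label{near}
\prod_{v\text{ near}}M_v\le\M(\tau)^{15/h}.
\end{equation}
Cut the edge above each non-root node whose depth lies in $r+h\Z$. Call a pattern \emph{crossing} if it contains both ends of a cut edge. Patterns have height at most $7$. So all nodes of a crossing pattern $p$ are near, and so is the root of $\tau(p)$.

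\smallskip
\emph{Step 3: factorization.}
Iterating \eqref{Pi} writes $U_\tau$ as a sum over all families of pairwise disjoint patterns in $\tau$. In the term belonging to a family, each of its patterns $p$, with top $v$, acts as $\cP_v\I\cO_p$. Each remaining vertex $v$ acts as $(f_1,f_2,f_3)\mapsto-\cP_v\I(f_1f_2f_3)$.

Group these terms according to the set $\mathcal A$ of crossing patterns in the family. A vertex is the top of at most six patterns, so there are at most $7^n$ groups. Fix $\mathcal A$. The nodes of $\tau$ are then partitioned into \emph{pieces}: the patterns in $\mathcal A$, and the connected components that remain after deleting these patterns and the cut edges.

We turn each component into a tree $S$ of height at most $h$ by replacing every missing child with a bare input having the same label. Patterns are connected. Hence the non-crossing patterns disjoint from those of $\mathcal A$ are exactly the patterns of the trees $S$. By multilinearity, the sum of the group is therefore the composition, along $\tau$, of the maps $\Pi_S$ and the maps $\cP_v\I\cO_p$, $p\in\mathcal A$.

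\smallskip
\emph{Step 4: conclusion.}
Estimate this composition by \eqref{cr1}, \eqref{cr2}, and \eqref{piece}. Consider a piece that contains a vertex but not the root of $\tau$. Its output $g$ vanishes at $t=0$. By causality, we may replace $g$ with $g(\cdot\wedge T)$ and apply \eqref{cr3}. A piece has at most $3^h$ vertices, so we gain at least $3^{-h}n-1$ factors $T^{\frac14}$.

There are at most $3n+1$ pieces and at most $2n+1$ inputs of $\tau$, and each costs a factor $C\rho$. Every positive power of a label occurs at a near node. Every node that is not near lies in a piece to which \eqref{piece} applies. The labels therefore contribute at most
\[
\M(\tau)^{-\frac\eps2}\prod_{v\text{ near}}M_v^{2A+1}\le\M(\tau)^{-\frac\eps4},
\]
by \eqref{near} and the choice of $h$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:main}}

There are at most $C^n$ shapes with $n$ vertices. For each of them, the sum of $\M(\tau)^{-\eps/4}$ over all labels is at most $C^n$. Enlarge $\cC$ by a constant and take $T=\rho^{-\theta}$ with $\theta$ large. Then Proposition \ref{PROP:sum} yields
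\begin{equation}\label{abs}
\sum_{n\ge1}2^n\sum_{\tau\text{ with }n\text{ vertices}}\ \sup_N\|U_\tau\|_{C([0,T];H^{-3/8})}<\infty .
\end{equation}
The trees without vertices sum to $(1+\D)(X_N+z_N)$.

Fix $N$. A tree with $n$ vertices has frequencies $O(nN)$, so by \eqref{abs} the series $u_N:=\sum_\tau U_\tau$ converges absolutely in $C([0,T];H^m)$ for every $m$. We may therefore sum \eqref{Pi} over all trees. The tadpoles have three positions, and they sum to $3\sigma_Nu_N$. The sunsets have nine positions and two pairings each, and they sum to $-18\cR u_N$. Thus
\[
u_N=(1+\D)\Big[X_N+z_N-\I\big(u_N^3-3\sigma_Nu_N+18\cR u_N\big)\Big].
\]
By \eqref{res} and $\fS=\cR-\gamma_N$, this gives
\[
u_N=X_N+z_N-\I\big(u_N^3-(3\sigma_N-18\gamma_N)u_N\big),
\]
which is \eqref{SNLWN} with the counterterm \eqref{cN}. Spatially smooth solutions are unique by Gronwall's inequality. This proves (i).

A fixed labeled tree involves finitely many frequencies. By Lemma \ref{LEM:sun}, each $U_\tau$ therefore converges as $N\to\infty$, to a limit that does not depend on $\chi$. By \eqref{Xbd} and \eqref{Tbd},
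\[
\sup_N\|P_M\D(X_N+z_N)\|_{C(J;L^2)}\les\rho M^{\be+\kk-1}\le\rho M^{\frac18}.
\]
Together with \eqref{abs} and dominated convergence, this proves (ii) and the first two assertions of (iii). Each $U_\tau$ is a continuous homogeneous polynomial in $(u_0,u_1)$, and our bounds are uniform on balls of complex-valued data. This gives analyticity. \qed

\section{On the construction of the stochastic objects}\label{SEC:4}

We first prove Lemma \ref{LEM:sun}. In Subsection \ref{SUB:diag} we reduce Proposition \ref{PROP:sto} to a counting problem on a graph, and we solve that problem in the remaining subsections.

\subsection{Proof of Lemma \ref{LEM:sun}}\label{SUB:sun}

Write $r=t-t'$ and $\G(k)=\G(t,t',k)$. Let $R$ and $C$ also denote the distributions on $\T^d$ with Fourier coefficients $R(r,k)$ and $C(t,t',k)$, so that $\G=\ft{RC^2}$. We claim that
\begin{equation}\label{G1}
|\G(k)|\les r^{-1-\kk}\jb{rk}^{\frac\kk2}.
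\end{equation}

Assume \eqref{G1} for the moment. By finite speed of propagation, $RC^2=\psi(\cdot/r)RC^2$ for a fixed bump function $\psi$ supported in $\{|x|\le2\}$. Hence $\G$ equals its convolution with a constant multiple of $r^d\ft\psi(r\,\cdot)$, and
\begin{equation}\label{G2}
|\G(k)-\G(0)|\les r^{-\kk}|k|\qquad\text{for }r|k|\le1 .
\end{equation}
Now write, with all integrals taken over $t'\in[0,t]$,
\begin{align*}
\fS f(t)={}&\int_{r>1/\ld}\big(\G(k)f(t')-\G(0)f(t)\big)\,dt'+\int_{r<1/\ld}\big(\G(k)-\G(0)\big)f(t')\,dt'\\
&-\int_{r<1/\ld}\G(0)\int_{t'}^tf'(t'')\,dt''\,dt'.
\end{align*}
By \eqref{G1} and \eqref{G2}, this is \eqref{Srep} with the stated bounds. The proof of \eqref{G1} below is bilinear in the two factors $C$. It uses only the form \eqref{cov}, the evenness of $c$, and finitely many symbol seminorms of orders $2\be-d$ and $2\be-d-1$. The last assertion of the lemma thus follows from the convergence of $c$ and $c_j$. It remains to prove \eqref{G1}.

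\medskip\noindent
$\bullet$ \textbf{Case 1:} $d=3$.\quad
Here $R$ is the sum of a bounded function and $O(r)$ times the uniform probability measure on the sphere $|x|=r$. Since $\|C\|_{L^2}\les1$, it suffices to show that $\fint_{|x|=r}|C|^2\les r^{-4\be}$.

Let $K$ be the function with Fourier coefficients $c(k)$. It is even, and $|\nb^jK(y)|\les|y|^{-2\be-j}$ for $|y|\le\pi$. By \eqref{cov}, $C=\vartheta\cos(r|\nb|)K+C'$, where the coefficients of $C'$ are $O(\jb k^{2\be-4})$. In particular $\|C'\|_{H^1}\les1$. The divergence theorem for $|C'|^2x/|x|$ and Hardy's inequality give $\fint_{|x|=r}|C'|^2\les r^{-2}\le r^{-4\be}$.

For the main term, let $|x|=r$. Kirchhoff's formula reads
\[
\cos(r|\nb|)K(x)=\fint_{S^2}\big(K(y)+r\zeta\cdot\nb K(y)\big)\,d\zeta,\qquad y=x+r\zeta .
\]
Let $\zeta'$ be the image of $\zeta$ under the rotation by $\pi$ about the axis $\R x$, and put $y'=x+r\zeta'$. Then $|y'|=|y|$ and $|y+y'|=|y|^2/r$. Since $\nb K$ is odd,
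\[
r\zeta\cdot\nb K(y)+r\zeta'\cdot\nb K(y')=(y-y')\cdot\nb K(y)+r\zeta'\cdot\big(\nb K(y)-\nb K(-y')\big)=O(|y|^{-2\be}).
\]
Here we used the mean value theorem when $|y|\le r/2$, and the bound on $\nb K$ otherwise. As $2\be<2$, we have $\fint|y|^{-2\be}d\zeta\les r^{-2\be}$, which gives the required bound.

\medskip\noindent
$\bullet$ \textbf{Case 2:} $d\ge4$.\quad
Put $C_M=P_MC$, so that $\|C_M\|_{L^2}\les M^{2\be-\frac d2}$. Since $r\le t\pm t'\le2$, Poisson summation and the standard stationary phase bound for half-waves give
\[
\|C_M\|_{L^\infty}\les M^{2\be}\jb{rM}^{-\frac{d-1}2}\le M^{2\be}\jb{rM}^{-\frac32}=:a_M .
\]
Let $M\ge M'$ and $Q=M'+|k|+r^{-1}$. We show that
\begin{equation}\label{G3}
\big|\ft{RC_MC_{M'}}(k)\big|\les M^{2\be-1}\min(1,Q/M)\,a_{M'}.
\end{equation}
Summing \eqref{G3} over $M$ gives $Q^{2\be-1}a_{M'}$. Summing this over $M'$ gives \eqref{G1}, because $4\be-1<\frac32$.

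Only the coefficients of $R$ in a ball of radius $O(M)$ contribute to \eqref{G3}, and they have $\ell^2$-norm $O(M^{\frac d2-1})$. So H\"older's inequality proves \eqref{G3} when $M\les Q$. For all $M$, it also handles the terms $c_j$ in $C_M$.

Suppose now that $M\gg Q$. Up to a bounded factor, what remains is
\[
\sum_q\ft{C_{M'}}(k-q)\sum_{l+l'=q}W(l,l')\Big[\sin\big(r(\jb l+\jb{l'})\big)+\sin\big(r(\jb l-\jb{l'})\big)\Big].
\]
Here $|q|\les Q$, and $W$ is even, is supported in $|l|\sim|l'|\sim M$, and satisfies $|\nb^jW|\les M^{2\be-d-1-j}$.

For the first sine, the gradient of the phase in $l$ has length between $r$ and $2r<2\pi$. By Poisson summation and integration by parts, the inner sum is $O(M^{2\be-1}(rM)^{-3})$. This is acceptable, since $\|\ft{C_{M'}}\|_{\ell^1}\les(M')^{2\be}$.

The second sine is antisymmetric in $l,l'$. We may therefore replace $W$ by one half of
\begin{equation}\label{sine}
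W(l,l')-W(l',l)=W(l,l')-W(l-q,l'-q)=q\cdot W'(l,l'),
\end{equation}
where $|\nb^jW'|\les M^{2\be-d-2-j}$. Expand $W'$ in a Fourier series on a box of size $O(M)$, so as to separate $l$ and $l'$. The factor $q$ acts as a derivative on $e^{-ik\cdot x}C_{M'}$. H\"older's inequality with exponents $(2,2,\infty)$ now gives the bound $M^{2\be-2}Qa_{M'}$. This proves \eqref{G3} and the lemma. \qed

\subsection{From trees to a counting problem}\label{SUB:diag}

From now on, implicit constants may depend on the shape of $\tau$. Let $\tau$ have at least one vertex and $m$ inputs. Fix $t_*\in J$, $j\in\{0,1\}$, signs $\pm_i$, and integers $\mu_i$. Put $f_i=e^{i(\mu_i\pm_i\jb{k_i})t+ik_i\cdot x}$ and
\[
\mathcal Q=\sum_{k_1,\dots,k_m}\prod_{i=1}^m\jb{k_i}^{2\be-d}\,\big\|\dt^j\Pi_\tau(f_1,\dots,f_m)(t_*)\big\|_{H^{-3/8-j}}^2 .
\]
Our goal is the bound
\begin{equation}\label{goal}
\E\mathcal Q\les\M(\tau)^{-\eps_1}\prod_{i=1}^m\jb{\mu_i}^{2\kk},\qquad\eps_1=\eps_1(d,\be)>0 .
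\end{equation}

\smallskip\noindent\textbf{Diagrams.}
Consider a partial pairing of the noise leaves. It \emph{closes} a tadpole if it pairs all leaves of the tadpole among themselves. It closes a sunset if it pairs $\{\ell_1,\ell_2\}$ with $\{\ell_3,\ell_4\}$. We claim that, for deterministic inputs, $\Pi_\tau$ is the Wick expansion of the unrenormalized tree, restricted to the pairings that close no pattern.

Indeed, by induction and Wick's formula, $\Pi_{\tau_1}\Pi_{\tau_2}\Pi_{\tau_3}$ is the sum over the pairings that close no pattern below the root $v$. Those which close a given pattern $p$ with top $v$ sum to $\cO_p\Pi_{\tau(p)}$. (If $p$ is a sunset, such a pairing cannot close a pattern with top $w$.) Finally, no pairing closes two patterns with top $v$. For two tadpoles, this is because a subtree has an odd number of leaves. If one of the two is a sunset, it follows by looking at the partners of $\ell_1$ and $\ell_2$. This proves the claim.

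Hence $\E\mathcal Q$ is a sum over those complete pairings of the noise leaves in two copies of $\tau$ which close no pattern. Each pairing defines a connected $4$-regular graph $G$ on the vertices of the two copies. It has four kinds of edges:
\begin{itemize}
\item a \emph{tree edge} from each non-root vertex to its parent;
\item the \emph{root edge} $e_*$ between the two roots;
\item a \emph{noise edge} between the parents of any two paired leaves;
\item an \emph{input edge} between the parents of the two copies of each input.
\end{itemize}
There are no loops, since a loop would close a tadpole. The \emph{output edge} of a vertex is the tree edge to its parent, or $e_*$ for a root. An edge other than $e_*$ is \emph{dressed} if the child vertex, or one of the leaves, that it represents is dressed.

A \emph{flow} assigns a momentum $k_e\in\Z^d$ to each directed edge. The momentum changes sign with the direction, and the outgoing momenta at each vertex sum to zero. The contribution of $G$ is the sum over flows of the integral of $\prod_eK_e$ over the vertex times $t_v\in J$. The kernel $K_e$ depends on $k_e$ and on the times at the two ends of $e$. It restricts to $\jb{k_e}\sim M_e$, where $M_e$ is the label of a node represented by $e$. Note that $\prod_eM_e\gtrsim\M(\tau)$. Write $M_{\max}=\max_eM_e$.

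\smallskip\noindent\textbf{Kernels.}
Define the exponent $x_e$ to be
\begin{equation}\label{xe}
-1\ \text{(tree edges)},\qquad2\be-d\ \text{(noise and input edges)},\qquad-\tfrac{11}4\ \text{(root edge)},
\end{equation}
with $\kk-1$ added if $e$ is dressed. Let $\ell^{1+}=\bigcap_{p>1}\ell^p$. By Young's inequality, this class is closed under convolution. We claim that
\begin{equation}\label{Ke}
K_e(t,t')=M_e^{x_e}\sum_{\pm,\pm'}e^{\pm it\jb{k_e}\pm'it'\jb{k_e}}\,b_{\pm,\pm'}(t,t'),
\end{equation}
where the functions $b_{\pm,\pm'}$, extended by zero to $(\R/2\pi\Z)^2$, have Fourier coefficients dominated by a fixed sequence in $\ell^{1+}(\Z^2)$. For the $i$th input edge, there is an extra factor $e^{i\mu_i(t-t')}$ if it is bare, and $\jb{\mu_i}^{2\kk}$ if it is dressed.

To check this, call $\sum_\pm e^{\pm it\jb k}b_\pm(t)$ a \emph{wave of size $a$} if $\|b_\pm\|_{BV}\les a$. The Fourier coefficients of $b_\pm$ are then $O(a\jb\mu^{-1})$. So averages of products of a wave in $t$ and a wave in $t'$ have the required form. Note that $\I F$ is a wave of size $\jb k^{-1}\|F\|_{L^\infty}$. Also, for fixed $t$, both $R_{t'}(t)$ and $\jb k^{-1}\dt R_{t'}(t)$ are waves in $t'$ of size $\jb k^{-1}$. By \eqref{Srep}, $(\fT R_{t'})(t)$ is then a wave in $t'$ of size $\jb k^{\kk-1}$. Apart from the frequency cutoffs, the kernels are as follows.
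\begin{itemize}
\item A bare tree edge has kernel $R_{t'}(t)$. Here we use that $\ind_J(t)\ind_J(t')\ind_{(0,\pi)}(t-t')$ has coefficients in $\ell^{1+}$.
\item A dressed tree edge has kernel $\int R_{t''}(t)\,(\fT R_{t'})(t'')\,dt''$.
\item The root edge has kernel $\jb k^{-\frac34}g(t)g(t')$, where $g(t)=\jb k^{-j}(\dt^j\D^\iota R_t)(t_*)$ is a wave of size $\jb k^{-1}$.
\item A noise edge has kernel $\mathsf a^2\jb k^{2\al}\int(\D^\iota R_{t''})(t)\,(\D^{\iota'}R_{t''})(t')\,dt''$, plus two products of waves that come from the Gaussian data.
\item An input edge has kernel $\jb k^{2\be-d}g(t)\overline{g(t')}$, where $g=\D^\iota e^{i(\mu_i\pm_i\jb k)t}$. If $\iota=1$, use \eqref{Tbd} with $\ld=\jb k+|\mu_i|$.
\end{itemize}
This proves \eqref{Ke}.

\smallskip\noindent\textbf{Bubbles.}
A \emph{bubble} $b$ consists of a bare tree edge and a bare noise edge with the same ends. Distinct bubbles share no edge, since no sunset is closed. Let $l,l'$ be the momenta of the two edges in the same direction, let $q=l+l'$, and let $M_b$ be the smaller of the two numbers $M_e$. For the bubble, we replace \eqref{Ke} by the expansion that \eqref{cov} provides.

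The terms $c_j$ carry an extra factor $O(M_b^{-1})$. The main term is the sum of two sines, as in Subsection \ref{SUB:sun}. The rest of the integrand depends on $l,l'$ only through $q$. So for $|q|\ll M_b$ we may apply \eqref{sine} to the second sine, and we gain a factor $O(|q|/M_b)$. Thus, in each resulting term, either the phases $\jb l,\jb{l'}$ have equal signs at both ends of $b$, or there is an extra factor $O(\varpi_b)$, where
\[
\varpi_b=\min(1,\jb q/M_b).
\]
In the first case we set $\varpi_b=1$.

\smallskip\noindent\textbf{Time integration.}
Fix one term of these expansions, and let $\Omega_v=\sum_{e\ni v}\pm\jb{k_e}$ be the phase at $v$. Its fractional part contributes a factor with bounded $BV$-norm. By \eqref{Ke}, the time integral is therefore at most
\[
\eta\big((\lfloor\Omega_v\rfloor)_v\big)\prod_eM_e^{x_e}\prod_b\varpi_b\prod_i\jb{\mu_i}^{2\kk},
\]
where $\eta$ is a translate, depending on the $\mu_i$, of a fixed sequence in $\ell^{1+}$. Each $\lfloor\Omega_v\rfloor$ takes $O(M_{\max})$ values. By H\"older's inequality, the sum of $\eta$ over these values is $O(M_{\max}^\dl)$ for every $\dl>0$.

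A \emph{channel} at a vertex is a partition of its four edges into two pairs. Its momentum $q$, defined up to sign, is the sum of the outgoing momenta in one pair. At the cost of a power of $\log(2M_{\max})$, we fix the dyadic size of $\jb q$ for every channel. Then \eqref{goal} follows once we prove
\begin{equation}\label{goal2}
\cN\prod_eM_e^{x_e}\les\prod_eM_e^{-\eps_0},\qquad\cN:=\sum_{\text{flows}}\ \prod_b\varpi_b,
\end{equation}
for some $\eps_0=\eps_0(d,\be)>0$. The sum is over the flows with the prescribed sizes and with each $\Omega_v$ in a prescribed unit interval.

Lemma \ref{LEM:count} gives the following \emph{pair estimate}.
\begin{itemize}
\item[(E)] Suppose that two of the momenta at a vertex of $G$ are fixed and have sum $q$. Let $M$ be the smaller size of the other two. Then these can be chosen in $O(M^d/\min(M,\jb q))$ ways. If they form a bubble $b$, then the number of choices, weighted by $\varpi_b$, is $O(M^{d-1})$.
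\end{itemize}

\subsection{Splitting and orienting the graph}

List the number $1$, the numbers $M_e$, and the channel sizes in increasing order. Break the list wherever the ratio of two consecutive terms exceeds a large constant depending on $G$, and replace each number by the first one in its group. This changes the numbers by bounded factors. We call the new numbers \emph{scales}, and we keep the notation $M_e$. We may assume that $\cN\ne0$. Then the following holds.
\begin{itemize}
\item[(S)] If an edge or channel momentum is a signed sum of distinct other such momenta, then its scale is at most the largest of their scales. If the sum is empty, its scale is $1$.
\end{itemize}

\smallskip\noindent\textbf{Splitting.}
To \emph{split} a vertex along a channel means to replace it by two \emph{half atoms}, each carrying one of the two pairs. They are joined by a new edge, the \emph{link}, which has the momentum and the scale $L$ of the channel. The edges of $G$ are called \emph{ordinary}.

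All edge cuts of $G$ are even. So a cut vertex of $G$ has two edges on either side, and we split it along this channel. Here $q=0$ and $L=1$. Consider any other vertex, with edge scales $M_1\ge M_2\ge M_3\ge M_4$. If it has a channel with $L^2<M_3$, we split it along one such channel. In this case $M_4=M_3>L^2$, by (S). The vertices that are not split are called \emph{whole atoms}. All their channels satisfy
\begin{equation}\label{whole}
L^2\ge M_3 .
\end{equation}

Let $\GG$ be the resulting graph. Its bridges are exactly the links of the cut vertices of $G$. Deleting them leaves \emph{components} $\HH$. Each component consists of one block, because an atom cutting it would have four edges and would be a cut vertex of $G$.

\smallskip\noindent\textbf{Orientation.}
Orient the bridges away from the component that contains $e_*$. In each component $\HH$, list the edges in order of decreasing scale, and apply Lemma \ref{LEM:orient} with the following poles.
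\begin{itemize}
\item[(a)] If $e_*\in\HH$, then $x_\pm$ are the ends of $e_*$.
\item[(b)] If $e_*\notin\HH$ and $\HH$ meets at least two bridges, then $x_-$ lies on the incoming bridge and $x_+$ lies on another one.
\item[(c)] Otherwise, $x_\pm$ are the ends of the last edge of $\HH$.
\end{itemize}
The resulting orientation of $\GG$ is acyclic. We fix a compatible linear order of the atoms.

\smallskip\noindent\textbf{Blocks and sites.}
For dyadic $\ld\ge2$, let $\GG_\ld$ be the subgraph formed by the edges and links of scale at least $\ld$. By (S) and conservation of momentum, it has no bridges. Its blocks are bipolar.

Let $B$ be a block of $\GG_\ld$, and let $\ell(B)$ be its number of edges, minus its number of atoms, plus one. Contract the links in $B$, which does not change $\ell(B)$, and call the resulting vertices \emph{sites}. If a link lies in $B$, then so do the four ordinary edges of its vertex. A site has valence $2$, $3$, or $4$, and we call it a \emph{boundary site} if its valence is at most $3$. Lemma \ref{LEM:orient}\,(i) and our choice of poles give the following.
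\begin{itemize}
\item[(P)] Suppose that $e_*\notin B$ and that $B$ is not a component of type (c). Then both poles of $B$ are boundary sites. In particular, no site of valence $4$ contains $x_-$ or $x_+$.
\end{itemize}
Indeed, in this situation $x_-$ and $x_+$ each lie on an edge outside $B$.

A site of $B$ is \emph{charged} if it is a half atom with one incoming and one outgoing ordinary edge, and its link has scale $1<L<\ld$. We call $B$ a \emph{triangle} if $e_*\notin B$ and $B$ has exactly three sites, of valences $3,4,3$. The middle site is then joined to each of the others by two edges, and these two are joined by one edge.

\subsection{The multiscale count}

For a block $B$ of $\GG_\ld$, set
\begin{equation}\label{gB}
\begin{split}
g(B)={}&\#\{\text{sites of valence}\ge3\}-\#\{\text{charged sites}\}\\
&+\ind_{B\text{ is a bubble or a triangle}}-\ind_{B\text{ is a component of type (c)}}.
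\end{split}
\end{equation}
Below, $\prod_{\ld,B}$ runs over dyadic $\ld\ge2$ and over the blocks $B$ of $\GG_\ld$.

\begin{lemma}\label{LEM:N}
We have $\cN\les\prod_{\ld,B}2^{d\ell(B)-\frac12g(B)}$.
\end{lemma}

\begin{proof}
Let $o_B(v)$ be the number of edges of $B$ that leave the atom $v$, and put
\[
\cV_v=\prod_{\ld,B}2^{d(o_B(v)-1)_+}.
\]
Each block has exactly one sink, so
\[
\prod_v\cV_v=\prod_{\ld,B}2^{d\ell(B)}=:\cV .
\]
Go through the atoms in increasing order. At each atom the incoming momenta are already known, and we choose the outgoing ones. We shall bound the weighted number of choices by $O(\cV_v/g_v^+)$, for a suitable gain $g_v^+\ge1$. Reversing the orientation and the order defines gains $g_v^-$ in the same way. The geometric mean of the two counts gives
\[
\cN\les\cV\prod_v(g_v^+g_v^-)^{-\frac12}.
\]
It thus suffices to prove that
\begin{equation}\label{gain}
\prod_vg_v^+g_v^-\ge\prod_{\ld,B}2^{g(B)}.
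\end{equation}

Call an atom \emph{double} if it lies in two blocks of some $\GG_\ld$, and \emph{simple} otherwise. Half atoms are simple. For a simple atom, $\cV_v$ is the product of the $d$th powers of all outgoing scales except the largest. So $g_v^+=1$ is always allowed at a simple atom.

\medskip\noindent
$\bullet$ \textbf{Step 1: whole atoms.}\quad
Let $\Ld_v$ be the largest $\ld$ for which $v$ has at least three edges in one block of $\GG_\ld$, and let $\Ld_v=1$ if there is no such $\ld$. Then $v$ contributes the factor $\Ld_v$ to the right-hand side of \eqref{gain}, through the first term of \eqref{gB}. We show that $g_v^+g_v^-\ge\Ld_v$.

If $v$ is simple, then $\Ld_v=M_3$. Suppose that $v$ is double. Then its edges form two pairs, which lie in different blocks of $\GG_{2\Ld_v}$. The two edges in a pair have the same scale, since no $\GG_\ld$ has a bridge. Sum the conservation law over the connected component of $\GG_{2\Ld_v}-v$ attached to one pair. By (S), this shows that the channel formed by the two pairs has scale $L\le\Ld_v$. By Lemma \ref{LEM:orient}\,(ii), one of the pairs is entirely incoming or entirely outgoing.

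\smallskip
\emph{At least three outgoing edges.} We show that $g_v^+=\Ld_v$ is allowed, and we take $g_v^-=1$.

Let $v$ be simple. If all four edges are outgoing, first choose a momentum of smallest scale, and regard it as incoming. Let $k_0$ be the incoming momentum, of scale $M_0'$, and let $M_1'\ge M_2'\ge M_3'$ be the outgoing scales. Choose the momentum $k_3$ of scale $M_3'$, and apply (E) to the remaining pair. The number of choices is
\[
\les\sum_{|k_3|\les M_3'}\frac{(M_2')^d}{\min(M_2',\jb{k_0-k_3})}\les\frac{(M_2'M_3')^d}{\min(M_2',\max(M_0',M_3'))}.
\]
The last denominator is the third largest scale at $v$, that is, $\Ld_v$.

Let $v$ be double, with an outgoing pair of scale $M$. If all four edges are outgoing, first choose one momentum of the other pair, and regard it as incoming. What is left of $\cV_v$ is $M^d\Ld_v^d$. Choose the channel momentum, and apply (E) to the outgoing pair. This gives $O(L^d\cdot M^d/L)=O(M^d\Ld_v^{d-1})$ choices.

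The case of at least three incoming edges is symmetric.

\smallskip
\emph{Two incoming and two outgoing edges.} Let $M_{\rm in}$ be the smaller incoming scale and $M_{\rm out}$ the smaller outgoing scale. Let $L$ be the scale of the channel formed by the incoming pair and the outgoing pair. If $v$ is double, these are its two pairs. So $\cV_v=M_{\rm out}^d$ in all cases, and (E) allows
\begin{equation}\label{g22}
g_v^+=\min(L,M_{\rm out}),\qquad g_v^-=\min(L,M_{\rm in}).
\end{equation}
If $M_4=M_3$, then $g_v^+g_v^-\ge M_3$ by \eqref{whole}. If $M_4<M_3$, then $L\ge M_3$ by (S), and one of the two gains is at least $M_3$. In both cases, $g_v^+g_v^-\ge M_3\ge\Ld_v$.

\medskip\noindent
$\bullet$ \textbf{Step 2: half atoms.}\quad
Consider a split vertex with link scale $L$. It is a site of valence $4$ for $2\le\ld\le L$, so it contributes the factor $L$ to the right-hand side of \eqref{gain}. We may assume that $L>1$. Each of its halves $v$ falls under one of three cases.
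\begin{itemize}
\item Both ordinary edges of $v$ are outgoing and the link is incoming. Then the other half has already been treated, so (E) allows $g_v^+=L$. In the reversed situation, $g_v^-=L$.
\item One ordinary edge of $v$ is incoming and the other is outgoing. Then $v$ is a charged site for all $L<\ld\le L^2$. This reduces the right-hand side of \eqref{gain} by a factor of at least $L$.
\item All three edges of $v$ are outgoing, or all three are incoming. Then $v$ is $x_-$ or $x_+$.
\end{itemize}
So each half other than $x_\pm$ supplies a factor $L$, while only one such factor is needed. Both halves are poles $x_\pm$ only if the link is the last edge of a component of type (c). That component is then a block for all $2\le\ld\le L$, and the last term of \eqref{gB} supplies the factor.

\medskip\noindent
$\bullet$ \textbf{Step 3: triangles.}\quad
Let $w$ be the middle site of a triangle $B$ in $\GG_\ld$, with $\ld$ as large as possible. It suffices to find an additional factor $\ld$ at $w$. If $w$ is split, then by (P) both of its halves supply a factor $L\ge\ld$, and one of these is still unused.

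Let $w$ be whole. By (P), the other two sites are the poles of $B$, so \eqref{g22} applies. Let $e$ be the edge joining the poles. The fourth edge at a pole has scale less than $\ld$, so $L\ge M_e\ge\ld$ by (S). Hence both gains are at least $\ld$. The block of $\GG_{\Ld_w}$ that contains three edges at $w$ lies in $B$ and reaches both poles. It must therefore contain $e$. It also contains the incoming or the outgoing pair at $w$. So one of the gains is at least $\Ld_w$, and $g_w^+g_w^-\ge\ld\Ld_w$.

\medskip\noindent
$\bullet$ \textbf{Step 4: bubbles.}\quad
Let the bubble $b$ be a block of $\GG_\ld$ exactly for $\ld_b<\ld\le M_b$, where $1\le\ld_b<M_b$. Let $y_-$ be its source and $y_+$ its sink. We need an additional factor $M_b/\ld_b$.

The two edges of $b$ form an edge cut of $\GG_{2\ld_b}$, so their channel has scale at most $\ld_b$. Also $\Ld_{y_-}\le\ld_b$ if $y_-$ is whole. So the gain $g^+_{y_-}$ used so far is at most $\ld_b$. Call $y_-$ \emph{obstructed} if it is a half atom with an outgoing link, or a double atom with four outgoing edges. If $y_-$ is not obstructed, then $b$ is the pair chosen last at $y_-$, and the other two momenta of the vertex are known at that point. The second part of (E) then allows us to raise $g^+_{y_-}$ to $M_b$. The same holds for $y_+$ in the reversed count. It remains to check that $y_-$ and $y_+$ are not both obstructed.

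Suppose that one end of $b$ lies on a bridge. Then its vertex is a cut vertex of $G$, with $b$ as one of its two pairs. Since $G$ has no loops, the same is true of the other end. Hence $b$ is a component of type (b), and the link at $y_-$ is incoming.

Suppose that neither end lies on a bridge and that both are obstructed. Then they are the poles of a component of type (a) or (c), which is larger than $b$. So they are joined by a third edge. This edge is not a link, because $G$ has no loops. It is not ordinary either, because a half atom has only two ordinary edges and a double atom cannot have three parallel edges. This contradiction completes the proof of \eqref{gain}.
\end{proof}

\subsection{Power counting}\label{SUB:power}

Let $|B|$ be the number of ordinary edges of $B$, and define
\[
\deg B=d\ell(B)+\sum_{e\in B\text{ ordinary}}x_e-\tfrac12g(B).
\]
By Lemma \ref{LEM:N}, the left-hand side of \eqref{goal2} is $O(\prod_{\ld,B}2^{\deg B})$. Since $\prod_{\ld,B}2^{|B|}=\prod_eM_e$, the next lemma proves \eqref{goal2}, and hence \eqref{goal}.

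\begin{lemma}\label{LEM:deg}
There is $\eps_0=\eps_0(d,\be)>0$ such that $\deg B\le-\eps_0|B|$ for every block $B$.
\end{lemma}

\begin{proof}
Let $\deg^*B$ be the value of $\deg B$ at $\be=\frac58$. The tree edges, the links, and $e_*$ form a tree. So $B$ contains a noise edge or an input edge, and \eqref{xe} gives
\begin{equation}\label{dd}
\deg B\le\deg^*B-2(\tfrac58-\be).
\end{equation}

Call a site \emph{inner} if the output edge of its vertex is one of its edges in $B$, and \emph{outer} otherwise. If $B$ has $V$ sites, then $d\ell(B)=d+d|B|-dV$. Take $\be=\frac58$ and ignore dressing for the moment. Distribute the number $d+x_e$ between the two ends of $e$ as follows. An end at which $e$ is the output edge gets $d-\frac{13}8$, and any other end gets $\frac58$. This is exact, except that a remainder $\frac12-d$ is left for $e_*$. Now give each site a further $-d$, and a further $-\frac12$ if its valence is at least $3$. The sites receive the following \emph{weights}:
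\[
\begin{array}{c|ccc}
\text{valence}&2&3&4\\\hline
\text{inner}&-1&-\frac78&-\frac14\\[2pt]
\text{outer}&\frac54-d&\frac{11}8-d&\text{(does not occur)}
\end{array}
\]
Thus $\deg^*B$ equals $d$ (or $\frac12$, if $e_*\in B$) plus the sum of the weights, with these corrections:
\begin{itemize}
\item $+\frac12$ for each charged site, and $+\frac12$ if $B$ is a component of type (c);
\item $-\frac12$ for each dressed edge, and $-\frac12$ if $B$ is a bubble or a triangle.
\end{itemize}
Charged sites have valence $2$. So every site contributes at most $-\frac14$, including its charge, and
\[
\deg^*B\le d+\tfrac12-\tfrac14V\le d+\tfrac12-\tfrac18|B| .
\]
This proves the lemma for large $|B|$. By \eqref{dd}, it now suffices to show that $\deg^*B\le0$.

If $e_*\in B$, then $\deg^*B\le\frac12-\frac14V\le0$. So let $e_*\notin B$. Following output edges from any site, we reach an outer site. Hence the number $n$ of boundary sites is at least $1$. The number of sites of valence $3$ is even. A component of type (c) has $n=1$ and no charged site. In all other cases, (P) shows that at most $n-2$ sites are charged, since a charged site is not a pole. Let $V_4$ be the number of sites of valence $4$.

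\medskip\noindent
$\bullet$ \textbf{Case 1:} $n\ge3$.\quad
Bound the charges by adding $\frac12$ to the weight of every boundary site and subtracting $1$. Sites of valence $2$ then weigh at most $-\frac12$, and sites of valence $3$ at most $-\frac38$. Single out one outer site. If it has valence $2$, then
\[
\deg^*B\le\tfrac74-1-2\cdot\tfrac38=0 .
\]
Suppose that it has valence $3$. Then the other boundary sites weigh at most $-\frac78$ together, because if $n=3$ one of them has valence $2$. Hence $\deg^*B\le\frac{15}8-1-\frac78=0$.

\medskip\noindent
$\bullet$ \textbf{Case 2:} $n=2$.\quad
If both boundary sites are outer, then $\deg^*B\le\frac{11}4-d<0$. Otherwise one is outer and one is inner, and they have the same valence.

If the valence is $2$, then $\deg^*B\le\frac14-\frac14V_4$. We are done unless $V_4=0$ and no edge is dressed. In that case $B$ is a bubble, and $\deg^*B=-\frac14$.

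If the valence is $3$, then $\deg^*B\le\frac12-\frac14V_4$. We are done unless $V_4\le1$ and no edge is dressed. If $V_4=1$, then $B$ is a triangle, and $\deg^*B=-\frac14$. If $V_4=0$, then $B$ consists of a bare tree edge and two parallel bare noise edges. The pairing would then close a sunset, which is excluded.

\medskip\noindent
$\bullet$ \textbf{Case 3:} $n=1$.\quad
The boundary site is outer and has valence $2$, so $\deg^*B\le\frac54+\frac12-\frac14V_4$. All other sites descend from it and have all four of their edges in $B$. They are therefore exactly the vertices of two of its subtrees. These subtrees have no inputs, and their leaves are paired among themselves. Since no tadpole is closed, $V_4\ge7$. Hence $\deg^*B\le0$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:sto}}

Let $Z_j(t_*)^2$ be the sum of $\mathcal Q\prod_i\jb{\mu_i}^{-2}$ over all signs $\pm_i$ and integers $\mu_i$. By the Cauchy--Schwarz inequality, we have the pathwise bound
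\[
\|\dt^j\Pi_\tau(f_1,\dots,f_m)(t_*)\|_{H^{-3/8-j}}\le Z_j(t_*)\prod_{i=1}^m\|f_i\|_\cE
\]
for all $f_1,\dots,f_m\in\cE$. Since $2\kk<1$, \eqref{goal} gives $\E Z_j(t_*)^2\les\M(\tau)^{-\eps_1}$. By hypercontractivity and Fubini's theorem,
\[
\|Z_j\|_{L^p(\Omega\times J)}\les\M(\tau)^{-\eps_1/2}\qquad\text{for all }p<\infty .
\]
Let $M$ be the label of the root. We apply the Sobolev inequality
\[
\|g\|_{L^\infty(J)}\les M^{\frac1p}\big(\|g\|_{L^p(J)}+M^{-1}\|\dt g\|_{L^p(J)}\big)
\]
to $H^{-3/8}$-valued functions, with $p$ large. Writing $\Pi^N_\tau$ to display the cutoff, we conclude that all moments of $\|\Pi_\tau^N\|$ are $O(\M(\tau)^{-\eps_1/4})$, uniformly in $N$.

It remains to insert the supremum over $N$. Use \eqref{Pi}, \eqref{Xbd}, the bound $|\chi(k/N)-1|\les|k|/N$, and the last part of Lemma \ref{LEM:sun}. An induction on the tree with Bernstein's inequality shows that $\Pi_\tau^N$ has a limit $\Pi_\tau^\infty$, and that
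\[
\big\|\,\|\Pi_\tau^N-\Pi_\tau^\infty\|\,\big\|_{L^p(\Omega)}\les N^{-\dl}\M(\tau)^{C},
\]
where $C$ depends on the shape. By Fatou's lemma, $\Pi_\tau^\infty$ obeys the uniform bound above. Interpolating between the two estimates, we obtain
\[
\big\|\,\|\Pi_\tau^N-\Pi_\tau^\infty\|\,\big\|_{L^p(\Omega)}\les N^{-\dl'}\M(\tau)^{-\eps_1/8},
\]
where $\dl'>0$ depends on the shape but not on $p$. Take $p>1/\dl'$ and sum the $p$th powers over $N\in\N$. This proves the proposition with $\eps=\min(\eps_1,1)/8$. \qed

\begin{thebibliography}{99}

\bibitem{Baker} B.~S.~Baker, \emph{Approximation algorithms for NP-complete problems on planar graphs}, J. ACM 41 (1994), 153--180.

\bibitem{Bring} B.~Bringmann, \emph{Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: dynamics}, J. Eur. Math. Soc. 26 (2024).

\bibitem{BDNY} B.~Bringmann, Y.~Deng, A.~Nahmod, H.~Yue, \emph{Invariant Gibbs measures for the three dimensional cubic nonlinear wave equation}, Invent. Math. 236 (2024); arXiv:2205.03893.

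\bibitem{BCCH} Y.~Bruned, A.~Chandra, I.~Chevyrev, M.~Hairer, \emph{Renormalising SPDEs in regularity structures}, J. Eur. Math. Soc. 23 (2021), 869--947.

\bibitem{BT} N.~Burq, N.~Tzvetkov, \emph{Probabilistic well-posedness for the cubic wave equation}, J. Eur. Math. Soc. 16 (2014), 1--30.

\bibitem{DH} Y.~Deng, Z.~Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).

\bibitem{DNY} Y.~Deng, A.~Nahmod, H.~Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).

\bibitem{DNY2} Y.~Deng, A.~Nahmod, H.~Yue, \emph{The probabilistic scaling paradigm}, Vietnam J. Math. 52 (2024); arXiv:2308.08411.

\bibitem{Duch} P.~Duch, \emph{Renormalization of singular elliptic stochastic PDEs using flow equation}, arXiv:2201.05031.

\bibitem{GKO} M.~Gubinelli, H.~Koch, T.~Oh, \emph{Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity}, J. Eur. Math. Soc. 26 (2024), 817--874.

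\bibitem{Hairer} M.~Hairer, \emph{A theory of regularity structures}, Invent. Math. 198 (2014), 269--504.

\bibitem{Janson} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{LEC} A.~Lempel, S.~Even, I.~Cederbaum, \emph{An algorithm for planarity testing of graphs}, Theory of Graphs (Rome, 1966), Gordon and Breach, 1967, 215--232.

\bibitem{LLLOT} G.~Li, J.~Li, S.~Liu, T.~Oh, N.~Tzvetkov, \emph{Probabilistic well-posedness of dispersive PDEs beyond variance blowup II: quadratic nonlinear wave equation}, arXiv:2611.30936.

\bibitem{Liu} R.~Liu, \emph{Weak universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model}, arXiv:2610.15135.

\bibitem{LTW} R.~Liu, N.~Tzvetkov, Y.~Wang, \emph{Existence, uniqueness, and universality of global dynamics for the fractional hyperbolic $\Phi^4_3$-model}, arXiv:2311.00543.

\bibitem{OO} T.~Oh, M.~Okamoto, \emph{Comparing the stochastic nonlinear wave and heat equations: a case study}, Electron. J. Probab. 26 (2021); arXiv:1908.03490.

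\bibitem{OPT} T.~Oh, O.~Pocovnicu, N.~Tzvetkov, \emph{Probabilistic local Cauchy theory of the cubic nonlinear wave equation in negative Sobolev spaces}, Ann. Inst. Fourier 72 (2022), 771--830.

\bibitem{OWZ} T.~Oh, Y.~Wang, Y.~Zine, \emph{Three-dimensional stochastic cubic nonlinear wave equation with almost space-time white noise}, Stoch. Partial Differ. Equ. Anal. Comput. 10 (2022), 898--963; arXiv:2106.11803.

\bibitem{Riv} V.~Rivasseau, \emph{From perturbative to constructive renormalization}, Princeton University Press, 1991.

\end{thebibliography}

\end{document}
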